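# A singly exponential bound for the $K$-groups of abelian number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that
$$\log|K_j(\mathcal O_F)_{\rm tors}|\le (2f)^C j^3$$
for every abelian number field $F$ of conductor $f$ and every $j\ge3$. This is the type of growth in $j$ conjectured by Soulé. Earlier general bounds were doubly exponential in $j$, even for $F=\mathbb Q$. The proof shows that the twisted class groups occurring in the $K$-theory localization sequence are, up to a small index, generated by symbols of elliptic units, and it parametrizes these symbols by Bianchi modular symbols. We give applications to the splitting of the localization sequence and to Vandiver's conjecture.

## 1. Introduction and notation

In this paper $p$ is a prime number and $F$ is a number field, with ring of integers $\mathcal O_F$ and discriminant $D_F$. For an abelian group $A$, we write $A_{\rm tors}$ for the torsion subgroup and $A_p$ for the $p$-primary part. Constants implied by $O(\cdot)$ are absolute unless a subscript says otherwise.

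For $i\geq1$ there is a localization sequence
$$0\to K_{2i}(\mathcal O_F)\to K_{2i}(F)\to\bigoplus_{v\nmid\infty}K_{2i-1}(k_v)\to0. \tag{1}$$
Its right-hand term is known explicitly. Caputo [Ca] showed that, for odd $p$, the obstructions to splitting (1) at $p$ are coinvariants of twisted class groups of cyclotomic extensions of $F$. These obstructions, like the wild kernel, are subquotients of the finite group $K_{2i}(\mathcal O_F)$. One therefore wants to know how large this group can be, and which primes can divide its order. The present state of the question is as follows.

- If $F$ is real abelian and $i$ is odd, the order is essentially given by $\zeta_F(-i)$. In the other cases the analogous formula involves a Borel regulator, and a lower bound for the regulator is lacking. The first such groups are the $K_{4k}(\mathbb Z)$, whose vanishing is equivalent to Vandiver's conjecture [Ku].
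- Soulé [So1, So2] bounded the torsion of $K_j(\mathcal O_F)$, away from small primes, by counting cells in arithmetic quotients. His bounds were improved in [BEH] and [dT]. For $F$ totally real or CM of degree $d$, the latter paper bounds the *logarithm* of the order by $e^{O(j^2d\log jd)}|D_F|^{O(j^2)}$.
- Soulé conjectured [So2, §5.1] that $|K_j(\mathcal O_F)_{\rm tors}|\le\alpha\exp(\beta j^\gamma\log|D_F|)$ for fields of degree $d\geq2$, with $\alpha,\beta$ depending on $d$ and $\gamma$ absolute.

Our main result is Theorem 1 in Section 4, the inequality stated in the abstract. It establishes the conjectured growth in $j$, with $\gamma=3$, for every abelian field and with no prime excluded. In particular $|K_{4k}(\mathbb Z)|\le e^{O(k^3)}$. We do not obtain the conjectured dependence on $D_F$.

Instead of a general linear group whose rank grows with $j$, we use fixed congruence subgroups of $\mathrm{GL}_2$ over $\mathbb Z[\sqrt{-1}]$ and $\mathbb Z[\mu_3]$, and let the coefficients grow. In Section 2 we apply Kolyvagin's derivative [Ko] to one entry of a Steinberg symbol of elliptic units. The result is an element of Caputo's obstruction group, which can be computed by the formula of Tate and Keune. A nonvanishing lemma then shows that such elements generate almost all of the relevant $K$-group. That lemma combines Kummer's logarithmic derivatives, as used in [CW], with Sinnott's method [Si], which Lamplugh [La] adapted to CM curves. In Section 3 we show that all these symbols come from one finite group of modular symbols, whose order is bounded by Hadamard's inequality.

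Maps from modular symbols to $K_2$ were introduced by Busuioc [Bu] and Sharifi [Sh]; see also [Go] and [SV]. For Bianchi groups with trivial coefficients, Eisenstein maps to $K_2$ were constructed in [CV] and [LSSW]. The map of Section 3 is a variant of the one in [LSSW], with polynomial coefficients. We construct it directly, and the essential new point is the control of its image.

## 2. Elliptic units and Galois cohomology

From now on $F$ is abelian over $\mathbb Q$, of conductor $f$. We fix $n\ge3$ and put $k=n-2$ and $N=420f$.

**Notation 1.** Let $(M,\mathfrak l)$ be one of the pairs
$$\big(\mathbb Q(\sqrt{-1}),\,(2+\sqrt{-1})\big),\qquad \big(\mathbb Q(\sqrt{-3}),\,(2+\sqrt{-3})\big).$$
Write $\mathcal O=\mathcal O_M$, let $\mathrm{Nm}$ be the norm from $M$ to $\mathbb Q$, and put $l=\mathrm{Nm}\,\mathfrak l\in\{5,7\}$. The map $\mathcal O^\times\to(\mathcal O/\mathfrak l)^\times$ is bijective. We often identify an ideal of $\mathcal O$ with a generator.

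A prime $p$ is *admissible* for $M$ if it is unramified in $M$ and $p\ne l$. The primes above such a $p$ have norm at least $4$. Every prime is admissible for at least one of the two fields.

Let $M(m)$ be the ray class field of modulus $m$, and put $L=M(N)$. Then $F(\sqrt{-1})\subset L$ and $[L:\mathbb Q]\le 2N^2$.

Let $E/M$ be an elliptic curve with complex multiplication by $\mathcal O$. After twisting by a character with values in $\mathcal O^\times$, we may assume that $E[\mathfrak l]$ is rational. Fix an identification $E_{\rm tors}=M/\mathcal O$. By the theory of complex multiplication [dS, Ch. II], $E$ has good reduction outside $\mathfrak l$. For $\mathfrak l\mid m$ we have $M(E[m])=M(m)$, and the Galois group of this field over $M$ is
$$G_m=\{t\in(\mathcal O/m)^\times: t\equiv1 \bmod \mathfrak l\},$$
acting on $E[m]$ by multiplication. The cyclotomic character is $\mathrm{Nm}$. If $\pi\neq\mathfrak l$ is a prime of $M$, then $E[\pi]$ reduces to zero modulo the primes above $\pi$.

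Let $\theta$ be Kato's function ${}_l\theta_E$ [Ka, Prop. 1.3]. It has divisor $\delta=l^2(0)-E[l]$, and it is a unit on the complement of $E[l]$ over $\mathcal O[1/l]$. It satisfies
$$\prod_{e\in E[\alpha]}\theta(x+e)=\theta(\alpha x)\quad(\alpha\in\mathcal O\text{ prime to }l),\qquad\prod_{e\in E[l]}\theta(x+e)=1. \tag{2}$$
For the second identity, note that the product is a constant $c$, and that the first identity with $\alpha=2,3$ gives $c^4=c^9=c$. If the order of a torsion point $x$ is divisible by $\mathfrak l^2$, then $\theta(x)$ is a unit outside $l$.

**Notation 2.** Fix an admissible $p$. For a number field $L'$, put $R(L')=\mathcal O_{L'}[1/Np]$. Consider the finite group
$$H=H^2_{\text{ét}}(R(L),\mathbb Z_p(n)).$$
Let $q>1$ be a power of $p$ which kills $H$. Since $R(L)$ has $p$-cohomological dimension at most $2$, we have $H=H^2(R(L),\mu_q^{\otimes n})$. Fix a generator $\zeta$ of $\mu_q$, and let $\omega$ be the cyclotomic character modulo $p$.

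**Lemma 1.** *We have $|K_{2n-2}(\mathcal O_F)_p|\le|H|$ if $p$ is odd, and $|K_{2n-2}(\mathcal O_F)_2|\le4^{[F:\mathbb Q]}|H|$ if $p=2$.*

*Proof.* By the Rost–Voevodsky theorem, $K_{2n-2}(R(F))_p\cong H^2(R(F),\mathbb Z_p(n))$ for odd $p$. For $p=2$, the order of the first group is at most $2^{[F:\mathbb Q]}$ times that of the second [We, VI.8.2, VI.9.11]. Also $K_{2n-2}(\mathcal O_F)$ injects into $K_{2n-2}(R(F))$.

Corestriction on $H^2$ is surjective when the cohomological dimension is at most $2$. This applies to $L/F$ if $p$ is odd, and to $L/F(\sqrt{-1})$ if $p=2$. In the latter case, the cokernel of corestriction from $F(\sqrt{-1})$ to $F$ embeds in $H^3$ of a rank one $\mathbb Z_2$-sheaf. That group is a sum of groups of order at most $2$, indexed by the real places. ∎

**Notation 3.** Put $L_q=L(\mu_q)$. Let $A$ be the class group of $R(L_q)$, identified with the Galois group of its class field $\mathcal H/L_q$. Let $A'\subset A$ be the image of $\mathrm{Gal}(\overline M/M^{\rm ab})$. The twisted cycle class map, followed by corestriction, gives a $\mathrm{Gal}(L_q/M)$-equivariant map
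$$J:A\otimes\mu_q^{\otimes(n-1)}\to H.$$
We set $\Omega=J(A'\otimes\mu_q^{\otimes(n-1)})$.

**Lemma 2.** *The sum of $\log[H:\Omega]$ over all admissible $p$ is at most $nN^{O(1)}$.*

*Proof.* For a place $v\mid Np$ of $L$, put $w_v=|H^0(L_v,\mathbb Q_p/\mathbb Z_p(n-1))|$. The group $\Delta=\mathrm{Gal}(L_q/L)$ is cyclic, because $\sqrt{-1}\in L$. Hence the invariants and the coinvariants of a finite $\Delta$-module have the same order.

The Kummer sequence gives an exact sequence (compare [Ca, Prop. 3])
$$0\to A\otimes\mu_q^{\otimes(n-1)}\to H^2(R(L_q),\mu_q^{\otimes n})\to B\to0,\qquad B\subset\bigoplus_{v'\mid Np}\mu_q^{\otimes(n-1)},$$
where $v'$ runs over places of $L_q$. Corestriction identifies the coinvariants of the middle term with $H$. So $|\mathrm{coker}\,J|=|B^\Delta|\le\prod_vw_v$.

The group $A/A'=\mathrm{Gal}(\mathcal H\cap M^{\rm ab}/L_q)$ has trivial $\Delta$-action. It is a subquotient of $\prod_{\mathfrak q\mid Np}\mathcal O_{\mathfrak q}^\times$, and each factor has at most three topological generators. Thus $(A/A'\otimes\mu_q^{\otimes(n-1)})_\Delta$ has order at most $\prod_v w_v^3$. Therefore $[H:\Omega]\le\prod_{v\mid Np}w_v^4$.

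Put $d=[L:\mathbb Q]$. If $v\nmid p$, then $w_v$ is the $p$-part of $|k_v|^{n-1}-1$. The product of these numbers over all $p$ and all $v\mid N$ is at most $N^{dn}$.

If $v\mid p$, then $n-1$ kills a subgroup of index at most $d$ in $(\mathbb Z/w_v)^\times$. This forces $w_v\le4dn$, and in particular $w_v=1$ for $p>4dn$. By Chebyshev's estimate, these factors contribute $e^{O(d^2n)}$ in total. ∎

Let $Y$ be a finite étale $L$-scheme, viewed as a Galois set, and let $R(Y)$ be the normalization of $R(L)$ in it. Let
$$\mathrm{ch}:K_2(R(Y))\to H^2(R(Y),\mu_q^{\otimes2})$$
be the Galois symbol. Suppose that $P:Y\to\mathcal O/q$ satisfies $P(\sigma y)=\mathrm{Nm}(\sigma)^kP(y)$. For $\beta\in K_2(R(Y))$, put
$$\int_YP\,\beta=\mathrm{Tr}_{R(Y)/R(L)}\big(P\zeta^{\otimes k}\cup\mathrm{ch}\,\beta\big)\in H\otimes\mathcal O,$$
where $\mathrm{Tr}$ is the trace for a finite flat morphism. This is additive in $Y$, $P$ and $\beta$, and for $g:Y'\to Y$ we have
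$$\int_{Y'}(P\circ g)\,\beta=\int_YP\,g_*\beta. \tag{3}$$
Indeed, $K_2(R(Y))$ and $H^2(R(Y),\mathbb Z_p(2))$ inject into the corresponding groups of $Y$, where the Galois symbol commutes with transfers [Ta]. For the same reason, identities in $K_2(R(Y))$ can be checked over fields.

**Definition 1.** Let $m\neq0$ be a multiple of $N^2q$ in $\mathcal O$. For generators $x,y$ of the $\mathcal O$-module $E[m]$, put
$$[x,y]=\mathrm{Tr}_{R(M(m))/R(L)}\big(\zeta^{\otimes k}\cup\mathrm{ch}\{\theta(x),\theta(y)\}\big)\in H.$$
Let $\mathcal S\subset H$ be the subgroup generated by all differences $[x,y]-[x,ty]$, where $m,x,y$ are as above, $t$ is prime to $m$, and $t\equiv1\bmod N$. This subgroup is stable under $\mathrm{Gal}(L/M)$.

We need the following formula, due to Tate and Keune ([Ta, §6], [Ke]; see also [Ca, Lemmas 8 and 9]). Let $L'\supset L_q$ be a number field. Suppose that the tame symbol of $\eta\in K_2(L')$ at each $\lambda\nmid Np$ is the reduction of some $z_\lambda\in\mu_q$. Then $q\eta\in K_2(R(L'))$, and
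$$\mathrm{ch}(q\eta)=\pm\sum_\lambda\mathrm{cl}(\lambda)\otimes z_\lambda. \tag{4}$$
Here $\mathrm{cl}(\lambda)\in H^2(R(L'),\mu_q)$ is the cycle class, and the sign depends only on conventions.

For a prime $\lambda$ of $M(m)$, we write $[\lambda]\in A$ for the class of its norm to $L_q$.

**Lemma 3.** *Let $m$ be as in Definition 1. Let $\pi\equiv1\bmod m$ be a prime element of $\mathcal O$, and put $\nu=\mathrm{Nm}\,\pi-1$. There is a generator $\gamma$ of $(\mathcal O/\pi)^\times$ such that, for all generators $x,y$ of $E[m]$, the element*
$$\xi(x,y)=\sum_{\lambda\mid\pi}\mathrm{ind}_\lambda\theta(x)\cdot\mathrm{ind}_\lambda\theta(y)\cdot J\big([\lambda]\otimes\zeta_\lambda\otimes\zeta^{\otimes k}\big)$$
*lies in $\mathcal S$. Here $\lambda$ runs over primes of $M(m)$, $\mathrm{ind}_\lambda$ is the logarithm to the base $\gamma$ modulo $\lambda$, and $\zeta_\lambda\in\mu_q$ is congruent to $\gamma^{\nu/q}$ modulo $\lambda$.*

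*Proof.* The prime $\pi$ splits completely in $M(m)$. The extension $M(m\pi)/M(m)$ is cyclic of degree $\nu$, totally ramified above $\pi$ and unramified outside $\mathfrak l\pi$. Let $\sigma$ generate its Galois group, and let $\mathrm N$ denote the norm and the transfer for this extension. Choose a uniformizer $\varpi$ of $M(\mathfrak l\pi)$ above $\pi$. Let $\gamma$ be the residue class of $\sigma\varpi/\varpi$, which generates $(\mathcal O/\pi)^\times$.

Take a generator $b$ of $E[\pi]$, and put $u=\theta(x+b)$ and $u'=\theta(y+b)$. By (2), $\mathrm Nu=\theta(\pi x)/\theta(x)=1$, and likewise $\mathrm Nu'=1$. By Hilbert's Theorem 90, $u'=\sigma\beta/\beta$ for some $\beta\in M(m\pi)^\times$.

Let $D=\sum_{j=0}^{\nu-1}j\sigma^j$, so that $(\sigma-1)D=\nu-\mathrm N$. Then $Du'=\kappa\beta^\nu$ with $\kappa\in M(m)^\times$. The projection formula gives
$$\mathrm N\{u,Du'\}=\{\mathrm Nu,\kappa\}+\nu\,\mathrm N\{u,\beta\}=q\eta,\qquad\text{where }\eta=(\nu/q)\,\mathrm N\{u,\beta\}.$$

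We compute the tame symbols of $\eta$. If $\lambda\nmid Np\pi$, then $\beta$ has the same valuation at all primes above $\lambda$, because $u'$ is a unit there. So the tame symbol at $\lambda$ is a power of $\mathrm Nu=1$.

If $\lambda\mid\pi$, then $u\equiv\theta(x)$ and $u'\equiv\theta(y)$ modulo the prime above $\lambda$. If $\beta$ has valuation $r$ at that prime, then $u'\equiv\gamma^r$, so $r\equiv\mathrm{ind}_\lambda\theta(y)\bmod\nu$. With the convention that $\{u,\beta\}$ has tame symbol $u^r$, the tame symbol of $\eta$ is therefore $\zeta_\lambda^{\,\mathrm{ind}_\lambda\theta(x)\,\mathrm{ind}_\lambda\theta(y)}$.

Apply (4), multiply by $\zeta^{\otimes k}$, and take the trace to $R(L)$. We obtain
$$\pm\,\xi(x,y)=\sum_{j=0}^{\nu-1}j\,[x+b,\,y+\sigma^jb].$$
We have $y+\sigma^jb=t_j(y+b)$ with $t_j\equiv1\bmod m$. Moreover $\sum j\equiv0\bmod q$, since $2q\mid\nu$. So the right side lies in $\mathcal S$. ∎

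To use Lemma 3, we must know that elliptic units are not $p$-th powers in enough eigenspaces. For a generator $x$ of $E[m]$ and a character $\rho:G_m\to\overline{\mathbb F}_p^\times$, put
$$\varepsilon(\rho)=\sum_{t\in G_m}\rho(t)\otimes\theta(tx)\in\overline{\mathbb F}_p\otimes (M^{\rm ab})^\times.$$
Since $\theta$ is invariant under $\mathcal O^\times$, a change of $x$ multiplies $\varepsilon(\rho)$ by a nonzero scalar.

**Lemma 4.** *Fix a prime $\mathfrak p\mid p$ of $M$, an integer $r\ge1$, and an ideal $\mathfrak n$ prime to $\mathfrak p\mathfrak l$. For $m=\mathfrak p^r\mathfrak n\mathfrak l^s$, write*
$$G_m=(\mathcal O/\mathfrak p^r)^\times\times(\mathcal O/\mathfrak n)^\times\times U_s,\qquad U_s=(1+\mathfrak l)/(1+\mathfrak l^s).$$
*If $s$ is large enough, then $\varepsilon(\rho)\ne0$ for every $\rho$ which is nontrivial on the first factor and faithful on $U_s$.*

*Proof.* The character $\rho$ is trivial on the $p$-group $1+\mathfrak p$, so (2) reduces us to $r=1$. Write $x=z+x_{\mathfrak n}+y$. Here $z$ and $x_{\mathfrak n}$ are fixed generators of $E[\mathfrak p]$ and $E[\mathfrak n]$, and $y$ generates $E[\mathfrak l^s]$.

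*Step 1: logarithmic derivatives.* Let $W$ be the valuation ring of the completed maximal unramified extension of $M_{\mathfrak p}$. The torsion points of order prime to $\mathfrak p$ are defined over $W$, and they inject into the reduction $\tilde E$. The formal group of $E$ at $\mathfrak p$ is a Lubin–Tate group. Hence $z$ generates a totally ramified extension $W[\varpi]$, with $\varpi^{e_0}=p$ and $e_0=\mathrm{Nm}\,\mathfrak p-1$, and the formal parameter of $z$ is a uniformizer. The Galois group $(\mathcal O/\mathfrak p)^\times$ acts on $\varpi$ through a faithful character $\tau$. Choose $j$ with $1\le j<e_0$ such that $\rho=\tau^{-j}$ on this group, where we reduce $\tau$ modulo $p$.

We have $W[\varpi]/p=\overline{\mathbb F}_p[\varpi]/(\varpi^{e_0})$. For a unit $u$ of $W[\varpi]$, let $\phi(u)$ be the coefficient of $\varpi^j$ in the element $u^{-1}\varpi\,du/d\varpi$ of this quotient. Then $\phi$ is a homomorphism to $\overline{\mathbb F}_p$, and $\phi(tu)=\tau(t)^j\phi(u)$. Extend it to the fraction field by $\phi(\varpi)=0$.

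For $Y\in E(W)$ reducing outside $\tilde E[l]$, we have $\phi(\theta(Y+z))=g_j(\tilde Y)$, where $g_j$ is a regular function on $\tilde E\setminus\tilde E[l]$. Let $X$ be the translate of the formal parameter to a point $e\in\tilde E[l]$. Near $e$, the function $\theta(Y+z)$ is $(X+c\varpi+\cdots)^{\delta(e)}$ times a unit. Here $c\ne0$ is independent of $e$, and the dots are higher powers of $\varpi$ with constant coefficients. Therefore
$$g_j=(-1)^{j-1}c^j\delta(e)X^{-j}+\text{terms of higher order in }X. \tag{5}$$

Put $g(Y)=\sum_{t\in(\mathcal O/\mathfrak n)^\times}\rho(t)g_j(Y+tx_{\mathfrak n})$. As $s$ and $\rho$ vary, only finitely many functions $g$ occur. For a character $\rho'$ of $U_s$, put
$$\Sigma(\rho')=\sum_{u\in U_s}\rho'(u)g(uy).$$
Applying $\phi$ to the sum defining $\varepsilon(\rho)$, regarded in $\overline{\mathbb F}_p\otimes M(m)^\times$, gives $-\Sigma(\rho)$.

*Step 2: $\Sigma(\rho)\ne0$ for large $s$.* Choose a finite field $\mathbb F_Q\supset\mathcal O/\mathfrak p$ over which all the functions $g$ are defined, with $Q\equiv1\bmod l$. Let $l^b$ exactly divide $Q-1$, and suppose $s\geq 2b$.

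The Frobenius of $\mathbb F_Q$ acts on $y$ through an element of $U_s$, because $E[\mathfrak l]$ is rational. So $\Sigma(\rho')^Q$ is a nonzero multiple of $\Sigma(\rho'^{\,Q})$.

Suppose that $\Sigma(\rho)=0$. The powers of $Q$ run through all classes congruent to $1$ modulo $l^b$ in $\mathbb Z/l^{s-1}$. Hence $\Sigma(\rho')=0$ whenever $\rho'$ agrees with $\rho$ on the subgroup $1+\mathfrak l^{s-b}$, which has order $l^b$. Fourier inversion gives
$$\sum_{u'\in1+\mathfrak l^{s-b}}\rho(u')g(u'uy)=0\qquad\text{for all }u\in U_s.$$
The rule $\psi((u'-1)y)=\rho(u')$ defines a faithful character $\psi$ of $E[\mathfrak l^b]$. Taking $u\equiv1\bmod\mathfrak l^b$, we see that
$$g_\psi(Y)=\sum_{e\in E[\mathfrak l^b]}\psi(e)g(Y+e)$$
vanishes at $l^{s-b}$ distinct points $uy$.

On the other hand, (5) shows that the coefficient of $X^{-j}$ in $g_\psi$ at $Y=-x_{\mathfrak n}$ is a nonzero multiple of
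$$\sum_{e,t}\psi(e)\rho(t)\,\delta\big(e+(t-1)x_{\mathfrak n}\big)=l^2.$$
Indeed, the term $E[l]$ of $\delta$ is invariant under $E[\mathfrak l]$, so it contributes zero. The term $l^2(0)$ contributes only for $e=0$ and $t=1$. Thus $g_\psi\ne0$. Since only finitely many functions $g_\psi$ occur, $s$ is bounded.

*Step 3: passage to $M^{\rm ab}$.* For large $s$ we now have a nonzero vector in $\overline{\mathbb F}_p\otimes M(m)^\times$, on which $\mathrm{Gal}(M^{\rm ab}/M)$ acts by $\rho^{-1}$. The kernel of the map to $\overline{\mathbb F}_p\otimes(M^{\rm ab})^\times$ is $\overline{\mathbb F}_p\otimes H^1(\mathrm{Gal}(M^{\rm ab}/M(m)),\mu_p)$, on which the action is by $\omega$. Since $\rho$ is ramified at $\mathfrak l$ and $\omega$ is not, our vector is not in the kernel. ∎

**Proposition 1.** *We have $\Omega\subset\mathcal S$.*

*Proof.* Suppose not. The abelian group $\mathrm{Gal}(L/M)$ acts on the nonzero finite $p$-group $\Omega/(\Omega\cap\mathcal S)$. So there are a character $\chi$ and a nonzero homomorphism $\varphi:\Omega\to\overline{\mathbb F}_p$ which kills $\Omega\cap\mathcal S$ and satisfies $\varphi\circ\sigma=\chi(\sigma)\varphi$.

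Fix $\mathfrak p\mid p$ and put $m=N^2q\,\mathfrak l^s$ with $s$ large. The group $(\mathcal O/\mathfrak p)^\times$ has at least three characters. We can therefore write
$$\omega^k\chi^{-1}=\rho_1\rho_2$$
on $G_m$, with both $\rho_i$ nontrivial on the factor at $\mathfrak p$ and faithful on the factor at $\mathfrak l$. By Lemma 4, $\varepsilon(\rho_1)$ and $\varepsilon(\rho_2)$ are nonzero. Fix the generator $x$ of $E[m]$ used to define them.

Consider three homomorphisms $\mathrm{Gal}(\overline M/M^{\rm ab})\to\overline{\mathbb F}_p$. The first is
$$\kappa_0(g)=\varphi J\big(g|_{\mathcal H}\otimes\zeta^{\otimes(n-1)}\big),$$
and the others are the Kummer characters $\kappa_1,\kappa_2$ of $\varepsilon(\rho_1),\varepsilon(\rho_2)$. All three are nonzero. Conjugation by $\sigma\in\mathrm{Gal}(\overline M/M)$ multiplies $\kappa_i$ by $\omega\rho_i(\sigma)$ for $i=1,2$. So the images of $\kappa_1$ and $\kappa_2$ are stable under the $l$-th roots of unity, and each has more than five elements. Since $\frac12+\frac15+\frac15<1$, some $g$ lies outside all three kernels.

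By Chebotarev's theorem, choose a prime of $\overline M$, prime to $m$, whose Frobenius over $M$ agrees with $g$ on $\mathcal H$, on $M(m)$ and on the $p$-th roots of all $\theta(tx)$. Let $\lambda_0$ and $\pi$ be the primes of $M(m)$ and $M$ below it. We may take $\pi\equiv1\bmod m$. The class $[\lambda_0]=g|_{\mathcal H}$ and its conjugates lie in $A'$. Hence the elements $\xi(x,tx)$ of Lemma 3, for $t\in G_m$, lie in $\Omega\cap\mathcal S$.

Put $I(t)=\mathrm{ind}_{\lambda_0}\theta(tx)\bmod p$. Then $\sum_t\rho_i(t)I(t)$ is a nonzero multiple of $\kappa_i(g)$. Likewise,
$$c=\varphi J([\lambda_0]\otimes\zeta_{\lambda_0}\otimes\zeta^{\otimes k})$$
is a nonzero multiple of $\kappa_0(g)$.

For $\lambda=\sigma^{-1}\lambda_0$ with $\sigma\in G_m$, we have $\mathrm{ind}_\lambda\theta(tx)\equiv I(\sigma t)$ and $\zeta_\lambda=\sigma^{-1}\zeta_{\lambda_0}$. It follows that
$$\varphi(\xi(x,tx))=c\sum_{\sigma\in G_m}\omega^k\chi^{-1}(\sigma)\,I(\sigma)\,I(\sigma t).$$
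Multiplying by $\rho_2(t)$ and summing over $t$, we get
$$0=c\,\Big(\sum_\sigma\rho_1(\sigma)I(\sigma)\Big)\Big(\sum_t\rho_2(t)I(t)\Big).$$
All three factors are nonzero, which is a contradiction. ∎

## 3. Modular symbols

We now bound $\mathcal S$ by a group which does not depend on $p$.

**Definition 2.** A *frame* $\mathcal F=(\Lambda,w,W)$ consists of a free $\mathcal O$-module $\Lambda$ of rank two and a decomposition $\Lambda/N\Lambda=(\mathcal O/N)w\oplus W$ into free modules of rank one. A *cusp* of $\mathcal F$ is a line in $\Lambda\otimes_{\mathcal O} M$ whose primitive vectors generate $W$ modulo $N$.

Let $D(\mathcal F)$ be the group of divisors of degree zero on the cusps. Let $V(\Lambda)$ be the $\mathcal O$-module of functions on $\Lambda$ spanned by the monomials
$$X_1^{a_1}X_2^{k-a_1}\,\overline X_1^{a_2}\overline X_2^{k-a_2}\qquad(0\le a_1,a_2\le k)$$
in the coordinates of any basis. It has rank $(k+1)^2$, and its elements satisfy $P(\alpha v)=\mathrm{Nm}(\alpha)^kP(v)$. Set
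$$\mathcal X=\bigoplus_{\mathcal F}\big(D(\mathcal F)\otimes V(\Lambda)\big)_{\mathrm{Aut}\,\mathcal F},$$
where the sum is over the finitely many isomorphism classes of frames. Denote the class of $((c_1)-(c_2))\otimes P$ by $\langle\mathcal F;c_1,c_2;P\rangle$.

If $v_i$ is a primitive vector on $c_i$, the *boundary* is
$$\partial\langle\mathcal F;c_1,c_2;P\rangle=P(v_1)\,[\mathcal F,c_1]-P(v_2)\,[\mathcal F,c_2].$$
It lies in the free $\mathcal O$-module on isomorphism classes of frames with a cusp.

Let $\ell$ be the least prime congruent to $-1$ modulo $N$. It is inert in $M$, and $\ell\le N^{O(1)}$ by Linnik's theorem. Put $a=\ell^2$. There are $a+1$ sublattices $\Lambda'\subset\Lambda$ with $\Lambda/\Lambda'\cong\mathcal O/\ell$. Each of them inherits a frame $\mathcal F'$ with the same cusps. Define
$$T\langle\mathcal F;c_1,c_2;P\rangle=\sum_{\Lambda'}\langle\mathcal F';c_1,c_2;P|_{\Lambda'}\rangle,\qquad\mathcal Q=\mathcal X/(T-1-a^{k+1})\mathcal X.$$

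Now let $p$ be admissible, and let $c_1\ne c_2$ be cusps of $\mathcal F$. Choose vectors $u_i=N\alpha_iv_i$, with $\alpha_i\in\mathcal O$ prime to $l$, such that $P\bmod q$ is invariant under translation by $\mathcal Ou_1+\mathcal Ou_2$. For example, $\alpha_1=\alpha_2=q$ will do. Embed the finite set
$$Y=(w+N\Lambda)/(\mathcal Ou_1+\mathcal Ou_2)$$
in $E_{\rm tors}^2$ by $xu_1+yu_2\mapsto(x,y)$. Its image is stable under $\mathrm{Gal}(\overline L/L)$, which acts by scalars congruent to $1$ modulo $N$.

The numbers $\det(w,v_i)$ are prime to $N$, whereas $N\mid\det(v_1,v_2)$. So the orders of $x$ and $y$ are divisible by $N^2$, and $\theta(x),\theta(y)$ are units outside $l$. We may thus put
$$\Phi(\mathcal F;c_1,c_2;P)=\int_YP\,\{\theta(x),\theta(y)\}. \tag{6}$$
Multiplying $u_1$ by $\alpha$ replaces $Y$ by its inverse image under $(x,y)\mapsto(\alpha x,y)$, and similarly for $u_2$. By (2) and (3), the value (6) is therefore independent of the $u_i$.

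**Lemma 5.** *Formula (6) defines an $\mathcal O$-linear map $\Phi:\mathcal Q\to H\otimes\mathcal O$.*

*Proof.* The expression (6) is linear in $P$, invariant under isomorphisms of frames, and antisymmetric in the cusps. We must check the three-term relation and the Hecke relation.

Let $c_1,c_2,c_3$ be distinct cusps, and take $u_i=Nqv_i$. On the abelian surface $\Lambda\otimes_{\mathcal O}E$, consider the finite set $Z=\{z:qz=w/N\}$. Let $f_{ij}:E^2\to\Lambda\otimes_{\mathcal O}E$ be the isogeny $(x,y)\mapsto xv_i+yv_j$. For the pair $(c_i,c_j)$, the set $Y$ is $f_{ij}^{-1}Z$. So by (3), the value (6) is
$$\int_ZP(Nqz)\,\Theta_{ij},\qquad\text{where }\Theta_{ij}=f_{ij*}\{\theta(x),\theta(y)\}.$$

For $z\in Z$, consider the smooth projective curve in $E^3$, possibly disconnected, given by
$$x_1v_1+x_2v_2+x_3v_3=z.$$
Each coordinate $x_i$ is a finite étale map from this curve to $E$. We apply the reciprocity law for Milnor $K$-theory [GS, §7.4] to $\{\theta(x_1),\theta(x_2),\theta(x_3)\}$. It says that the transfers of all the residues add up to zero in $K_2(L(z))$.

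Write $v_3\equiv\alpha v_1\bmod N$, with $\alpha$ prime to $N$. The points of the curve with $x_3=e\in E[l]$ are the points $(x-\alpha e,y,e)$ with $(x,y)\in f_{12}^{-1}(z)$. At these points $\theta(x_1)$ and $\theta(x_2)$ are finite and nonzero. Since $E[l]$ is rational over $L$, their total contribution is
$$\sum_{e\in E[l]}\delta(e)\,f_{12*}\{\theta(x-\alpha e),\theta(y)\}=l^2\,\Theta_{12}(z),$$
by the second identity in (2). Cyclic permutations preserve a symbol of length three. Hence $l^2(\Theta_{12}+\Theta_{23}+\Theta_{31})=0$. As $p\ne l$, the map $\Phi$ is well defined on $\mathcal X$.

For the Hecke relation, use the vectors $u_i=Nq\ell v_i$ for $\Lambda$, for all the $\Lambda'$, and for $\ell\Lambda$. The identity of characteristic functions
$$\sum_{\Lambda'}\mathbf 1_{\Lambda'}=\mathbf 1_\Lambda+a\,\mathbf 1_{\ell\Lambda}$$
then gives the same identity between the corresponding integrals. Multiplication by $-\ell\equiv1\bmod N$ identifies $\mathcal F$ with the frame on $\ell\Lambda$, and it multiplies $P$ by $a^k$. Thus $\Phi T=(1+a^{k+1})\Phi$. ∎

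**Lemma 6.** *The group $\mathcal S\otimes1$ is contained in $\Phi(\ker\partial)$.*

*Proof.* Let $m$ be as in Definition 1, and let $s_0$ and $t$ be prime to $m$. Put $x=s_0/m$. Then $\mathrm{Nm}(s_0)^k[x,tx]$ is the integral of $\mathrm{Nm}(s)^k\{\theta(s/m),\theta(ts/m)\}$ over the Galois orbit
$$\{(s/m,\,ts/m):s\in(\mathcal O/m)^\times,\ s\equiv s_0\bmod N\}.$$
By Möbius inversion, this integral is $\sum_d\mu(d)I_{d,t}$. Here $d$ runs over the squarefree divisors of $m$ prime to $N$, up to units, and $I_{d,t}$ is the integral over all $s\in\mathcal O/m$ with $s\equiv s_0\bmod N$ and $d\mid s$.

Choose one such $s$ and call it $s_d$. In $M^2$, put
$$e_1=d(1,t),\qquad v_1=(m/N,0),\qquad v_2=(0,m/N).$$
Let $\mathcal F_{d,t}$ be the frame with
$$\Lambda=\mathcal Oe_1+\mathcal Ov_2,\qquad w=(s_d/d)e_1,\qquad W=(\mathcal O/N)v_2.$$
The vector $v_1=\frac{m}{Nd}e_1-tv_2$ is primitive, and it is congruent to $-tv_2$ modulo $N$. So the two coordinate axes $c_1,c_2$ are cusps.

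Let $P$ be the $k$-th power of the norm of the first coordinate of $M^2$. It lies in $V(\Lambda)$. Since $q\mid m$, we may take $u_i=Nv_i$ in (6), and we find
$$I_{d,t}=\Phi\langle\mathcal F_{d,t};c_1,c_2;P\rangle,\qquad\partial\langle\mathcal F_{d,t};c_1,c_2;P\rangle=\mathrm{Nm}(m/N)^k\,[\mathcal F_{d,t},c_1].$$

In the basis $(e_1,v_2)$, the frame does not depend on $t$, and $v_1$ has coordinates $(m/Nd,-t)$. Two primitive vectors which are congruent modulo $N$ are equivalent under the principal congruence subgroup of level $N$. So the boundary depends only on $t$ modulo $N$. Hence $I_{d,t}-I_{d,t'}\in\Phi(\ker\partial)$ whenever $t\equiv t'\bmod N$. Since $\mathrm{Nm}(s_0)$ is prime to $p$, the lemma follows. ∎

**Lemma 7.** *The image of $\ker\partial$ in $\mathcal Q$ is a torsion group.*

*Proof.* It suffices to show that an $\mathcal O$-linear map $\phi:\mathcal X\to\mathbb C$ with $\phi T=(1+a^{k+1})\phi$ vanishes on $\ker\partial$.

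For each frame, put $\Gamma=\mathrm{Aut}\,\mathcal F$ and $V^*=\mathrm{Hom}_{\mathcal O}(V(\Lambda),\mathbb C)$, and let $\mathcal C$ be the set of cusps. The sum over all frames of the exact sequences
$$\mathrm{Hom}_\Gamma(\mathbb Z[\mathcal C],V^*)\to\mathrm{Hom}_\Gamma(D(\mathcal F),V^*)\to H^1(\Gamma,V^*)$$
is compatible with $T$.

The stabilizer of a cusp with primitive vector $v$ contains a lattice of unipotent matrices. This lattice is Zariski dense in $\mathbb G_a^2$, acting on $V^*\cong\mathrm{Sym}^k\otimes\overline{\mathrm{Sym}}{}^k$. Its invariants are therefore the multiples of evaluation at $v$. So the elements coming from the left-hand term factor through $\partial$. It remains to prove that $1+a^{k+1}$ is not an eigenvalue of $T$ on $\bigoplus_{\mathcal F} H^1(\Gamma,V^*)$.

We use differential forms on the disjoint union of the orbifolds $\Gamma\backslash\mathbb H^3$. The statements below can be checked on finite manifold covers, by averaging. A point of $\mathbb H^3$ is a positive Hermitian form $h$ on $\Lambda\otimes_{\mathcal O}\mathbb C$, normalized to have determinant $1$ on $\Lambda$. At this point we give $P$ the norm $\max_{h(v)=1}|P(v)|$, and we give $V^*$ the dual norm.

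Every class in $H^1$ is represented by a closed $L^1$ form. To see this near a cusp, use coordinates in which $h=y^{-1}|X_1-zX_2|^2+y|X_2|^2$, and regard $P(X;\overline X)$ as a polynomial in four independent variables. The torus at the cusp has $H^0$ and $H^2$ of dimension one, so its $H^1$ has dimension two. This $H^1$ is spanned by the closed invariant forms
$$P\mapsto P(z,1;1,0)\,dz,\qquad P\mapsto P(1,0;\bar z,1)\,d\bar z.$$
They are independent because, under the invariant pairing on $V^*$, each has square zero and their product is nonzero. Since $h(z,1)h(1,0)=1$, their pointwise norms are $O_k(y)$. This is integrable against $y^{-3}dy$ at infinity.

The infimum of the $L^1$ norms of the representatives of a class is a norm on $H^1$. Indeed, by Poincaré duality a nonzero class pairs nontrivially with a compactly supported closed form.

The operator $T$ is given by a correspondence whose two projections are local isometries of degree $a+1$. Passing from $\Lambda$ to $\Lambda'$ replaces $h$ by $a^{-1/2}h$, and this multiplies the norm of $P$ by $a^{k/2}$. So $T$ has operator norm at most $(a+1)a^{k/2}$. Finally, since $k\ge1$,
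$$1+a^{k+1}-(a+1)a^{k/2}=(a^{k/2}-1)(a^{k/2+1}-1)>0. \qquad∎$$

**Lemma 8.** *We have $\log|\mathcal Q_{\rm tors}|\le k^3N^{O(1)}$.*

*Proof.* We write down a presentation whose shape does not depend on $k$. Call a matrix or a vector *small* if its entries are at most $\exp(N^{O(1)})$ in absolute value. Call a formal integer combination of matrices small if it is a sum of at most $\exp(N^{O(1)})$ terms $\pm g$ with $g$ small.

Fix a finite presentation of $\mathrm{GL}_2(\mathcal O)$. By the Euclidean algorithm, a small element of this group is a word of length at most $\exp(N^{O(1)})$ in the generators, all of whose initial segments are small.

There are at most $N^8$ frames on $\mathcal O^2$. So each group $\Gamma=\mathrm{Aut}\,\mathcal F$ has index at most $N^8$, and it has a Schreier transversal consisting of words of length at most $N^8$. The Reidemeister–Schreier method now gives the following.

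- The group $\Gamma$ has a presentation with $N^{O(1)}$ small generators $g_i$ and with relators of bounded length.
- For small $\gamma\in\Gamma$, we can write $\gamma-1=\sum r_i(g_i-1)$ with small $r_i\in\mathbb Z[\Gamma]$.
- The $\Gamma$-orbits of cusps have $N^{O(1)}$ representatives $c_j$, spanned by small vectors, whose stabilizers have small generators. Every cusp spanned by a small vector is $\gamma c_j$ for some $j$ and some small $\gamma\in\Gamma$.

The $\mathbb Z[\Gamma]$-module $D(\mathcal F)$ is generated by the elements $(g_i-1)c_1$ and $c_j-c_1$. A complete set of relations consists of the Fox derivatives of the relators, together with
$$(b-1)(c_j-c_1)+(b-1)c_1=0,$$
where $b$ runs through the generators of the stabilizer of $c_j$. All the coefficients in these relations are small.

Each of the $a+1$ frames $\mathcal F'$ is carried to one of our representative frames by a small change of basis. So $T$ is also expressed on these generators by small combinations of integral matrices, acting on $P$ by substitution.

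Such a combination acts on the monomial basis of $V(\mathcal O^2)$ with entries at most $\exp(kN^{O(1)})$. Thus $\mathcal Q$ is the cokernel of an integer matrix with $r\le k^2N^{O(1)}$ rows and with entries bounded by $B=\exp(kN^{O(1)})$. The order of $\mathcal Q_{\rm tors}$ divides every nonzero minor whose size is the rank of this matrix. By Hadamard's inequality it is at most $(\sqrt r\,B)^r$. ∎

## 4. Main result

**Theorem 1.** *There is an absolute constant $C$ such that, for every abelian number field $F$ of conductor $f$ and every $j\ge3$,*
$$\log|K_j(\mathcal O_F)_{\rm tors}|\le(2f)^Cj^3.$$

*Proof.* Suppose first that $j=2n-2$ with $n\geq3$. Fix one of the two fields $M$, and let $p$ be admissible for it. By Proposition 1 and Lemmas 5, 6 and 7,
$$\Omega\otimes1\subset\mathcal S\otimes1\subset\Phi(\mathcal Q_{\rm tors}).$$
Since $H\otimes\mathcal O$ is a $p$-group, it follows that $|\Omega|\le|(\mathcal Q_{\rm tors})_p|$.

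The group $\mathcal Q$ does not depend on $p$. So Lemmas 2 and 8 give
$$\sum_{p\text{ admissible}}\log|H|\le\log|\mathcal Q_{\rm tors}|+nN^{O(1)}\le n^3N^{O(1)}.$$
Every prime is admissible for one of the two choices of $M$. Adding the two inequalities and applying Lemma 1 proves the theorem for even $j$, since $N=420f$.

If $j=2n-1$, the torsion subgroup has order at most $2^{[F:\mathbb Q]+1}w_n(F)$, where $w_n(F)=|H^0(F,\mathbb Q/\mathbb Z(n))|$ [We, VI.8.2, VI.9.11]. The argument at the end of the proof of Lemma 2 gives $\log w_n(F)=O(n[F:\mathbb Q])$. ∎

**Remark 1.** Suppose that the admissible prime $p$ divides none of the numbers $w_v$ of Lemma 2. For given $n$ and $N$, this excludes only finitely many $p$. Then $H=\Omega=\mathcal S$. So $K_{2n-2}(\mathcal O_L[1/Np])_p$ is generated by traces of twisted symbols of elliptic units, and it is a quotient of the torsion subgroup of the Eisenstein quotient $\mathcal Q$.

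**Remark 2.** It is essential to work over an imaginary quadratic field, even for $F=\mathbb Q$. With cyclotomic units, both characters $\rho_1,\rho_2$ in the proof of Proposition 1 would have to be even. The argument would then give no information on $K_{4k}(\mathbb Z)$.

## 5. Examples

**Example 1.** Take $F=\mathbb Q$. Theorem 1 gives
$$\log|K_j(\mathbb Z)_{\rm tors}|=O(j^3).$$
The exponent $3$ cannot be lowered to $1$. Indeed, the order of $K_{4k-2}(\mathbb Z)$ is essentially the numerator of $B_{2k}/4k$, whose logarithm has order of magnitude $k\log k$.

For odd $p$, let $A^{(i)}$ be the $\omega^i$-eigenspace of the $p$-class group of $\mathbb Q(\mu_p)$. Then $A^{(-i)}=0$ if and only if $K_{2i}(\mathbb Z)_p=0$ ([Ku]; see [Ca, Theorem 3]). Vandiver's conjecture asserts this vanishing for all even $i$.

We conclude that, for a given $i$, the eigenspace $A^{(-i)}$ vanishes for all but $O(i^3)$ primes, and that it vanishes whenever $\log p$ exceeds an absolute constant times $i^3$. The corresponding condition obtained from [dT] is $\log p>e^{O(i^2\log i)}$.

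**Example 2.** Fix an abelian field $F$ and a real number $\alpha<1/4$. By Theorem 1,
$$\sum_{i\le y}\log|K_{2i}(\mathcal O_F)|=O_F(y^4).$$
So at most $O_F(y^4/\log x)$ primes in $(x,2x]$ divide one of these orders. For $y=(2x)^\alpha$ this number is $o(x/\log x)$. Hence, for a set of primes $p$ of density one,
$$K_{2i}(\mathcal O_F)_p=0\qquad\text{for all }1\le i\le p^\alpha.$$

For these $p$ and $i$, the localization sequence (1) splits at $p$, and all of Caputo's obstruction groups vanish. Taking $F=\mathbb Q$, we find that almost all primes $p$ satisfy Vandiver's conjecture in every eigenspace $A^{(-i)}$ with $i$ even and $2\le i\le p^\alpha$. A statement of this kind for the groups $K_{4k-2}(\mathbb Z)$, where Bernoulli numbers are available, is proved in [C+].
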